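\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\osc}{\operatorname{osc}}

\title{Online Embedding of Metric Spaces into $\ell_1$:\\ the Trade-off between Distortion and Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider deterministic online embeddings of $n$-point metric spaces into $\ell_1^m$ against an adaptive adversary. For Hilbert space the optimal distortion is known to be $\sqrt n$, up to a logarithmic factor. For $\ell_1$ of unrestricted dimension the known bounds were $\Omega(\log n)$ and $O(\sqrt n\log n)$.

We determine the optimal distortion, up to a factor $n^{o(1)}$, for every dimension $m\ge n^5$, including $m=\infty$. It is
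\[
\max\Big\{\,n^{1/4},\ \sqrt{n/\log m}\,\Big\}.
\]
Thus $\ell_1$ is a polynomially better online host than Hilbert space, although in the offline worst case the two are equally good. The advantage grows with the logarithm of the dimension, and it stops growing at dimension about $2^{\sqrt n}$.
\end{abstract}

\section{Introduction}

Bourgain~\cite{Bou} proved that every $n$-point metric space embeds into $\ell_2$, and hence into $\ell_1$, with distortion $O(\log n)$. Expanders show that this is optimal for both hosts~\cite{LLR}. His construction needs the whole metric in advance. In the online setting the points arrive one at a time, and each must be placed for good before the next one is seen.

Indyk, Magen, Sidiropoulos and Zouzias~\cite{IMSZ} gave randomized online embeddings whose distortion depends on the aspect ratio of the input. Newman and Rabinovich~\cite{NR} studied deterministic embeddings against an adaptive adversary, and asked for bounds that depend on $n$ alone. They proved a lower bound of $\Omega(\sqrt n)$ for $\ell_2$, and deduced a bound of $\Omega(\sqrt{n/m})$ for any normed space of dimension $m$. For the hosts $\ell_1,\ell_2,\ell_\infty$ they left open what distortion is achievable between dimension one and exponential dimension. Bhore, Filtser and T\'oth~\cite{BFT} then essentially settled the case of Hilbert space, with an upper bound of $O(\sqrt n\log n)$.

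The case of $\ell_1$ remained open even with no restriction on the dimension. The Euclidean lower bound rests on uniform convexity, and its hard metrics embed well into $\ell_1$. To our knowledge, nothing beyond the offline $\Omega(\log n)$ has been published for this host. On the other side, the best upper bound was the one inherited from Hilbert space.

Our first result is an online embedding into $\ell_1^m$ with distortion $n^{o(1)}\max\{n^{1/4},\sqrt{n/\log m}\}$, for every $m\ge n^5$. The algorithm reuses the cuts built for large distances in order to separate small ones. Doing so without accumulating errors is the main difficulty. It is overcome by a structural theorem, which says roughly that an adversary with $n$ points cannot maintain two independent directions over more than $n^{1/2+o(1)}$ distance scales.

Our second result is a matching lower bound. The term $\sqrt{n/\log m}$ follows by combining the adversary of~\cite{NR} with the proof by Lee and Naor~\cite{LN} of the Brinkman--Charikar theorem~\cite{BC}. The term $n^{1/4}$ comes from an adversary who does maintain two directions, over about $\sqrt n$ scales, at a price of about $\sqrt n$ points per scale. Its metric is a variant of the diamondfold of Lee and Sidiropoulos~\cite{LS}, which is used in~\cite{AFGN} for a related offline lower bound.

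To sum up, the exponent of the optimal distortion is now known in all dimensions from $n^5$ on. We do not determine the $n^{o(1)}$ factor, and we make no claim about running time.

\section{Notations and Preliminaries}

{\bf Online embeddings:} The adversary exposes $x_1,\dots,x_n$, each with its distances to the earlier points. The embedder, who knows $n$, must fix $\phi(x_t)$ before $x_{t+1}$ is exposed. The distortion is the largest of the ratios $\|\phi(x_i)-\phi(x_j)\|/d(x_i,x_j)$ divided by the smallest. We write $D(n,m)$ for the least distortion that a deterministic embedder can guarantee in $\ell_1^m$, and $\ell_1^\infty$ means $\ell_1$.

\medskip\noindent
{\bf Elimination trees:} An {\em elimination tree} of a graph $G=(V,E)$ is a rooted tree on $V$ in which the ends of every edge of $G$ are {\em comparable}, that is, one is an ancestor of the other. Each vertex counts as its own ancestor, and $G_v$ is the set of descendants of $v$. The {\em depth} is the largest number of ancestors of a vertex. We use three standard facts (see~\cite{NO}).
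\begin{itemize}
\item Every connected vertex set has a {\em top}, a member that is an ancestor of all its members.
\item If the depth is at most $h$, every simple path has fewer than $2^h$ vertices.
\item Contracting edges does not increase the least possible depth.
\end{itemize}

\noindent
{\bf Functions and cuts:} In a connected unweighted graph, $d$ is the shortest-path metric and $B(z,s)$ is the closed ball. For $f:V\to\R$, we write $\osc(f,B)=\max_Bf-\min_Bf$, and $\Delta f$ for the difference of the values of $f$ at the pair under discussion. A {\em cut} is a set $\emptyset\ne A\ne V$. Its signed distance $u_A(v)$ is $d(v,V\setminus A)-\frac12$ for $v\in A$, and $\frac12-d(v,A)$ otherwise. This function is $1$-Lipschitz, and $|u_A(z)|\le s$ if and only if $A$ splits $B(z,s+\frac12)$.

\section{Our Results}

{\bf Online embeddings:} The trade-off is given by the following two theorems.

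\begin{theorem}\label{thm:upper}
For every $\epsilon>0$, all large enough $n$ and all $n^5\le m\le\infty$,
\[
D(n,m)\le n^{\epsilon}\max\big\{n^{1/4},\sqrt{n/\log m}\big\}.
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $3\le m\le\infty$,
\[
D(n,m)=\Omega\Big(\max\big\{n^{1/4}/\sqrt{\log n},\ \sqrt{n/\log m}\big\}\Big).
\]
The first bound also holds for the host $L_1$.
\end{theorem}

\noindent
{\bf Graphs of small depth:} The possible histories of the game form a tree of depth $n$, and only distances between comparable histories matter. So Theorem~\ref{thm:upper} reduces to a statement about graphs. In the next two theorems $\epsilon>0$ is fixed and $h$ is large enough. The graph $G$ is finite, connected and unweighted, and it has an elimination tree of depth at most $h$. Finally, $T$ is an integer with $h^{1/2+\epsilon}\le T\le h$, and $H=2^T$.

\begin{theorem}\label{thm:graph}
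There is a random function $F:V\to\R$ with the following properties.
\begin{enumerate}
\item On every edge, $\E|\Delta F|=O(1)$, and always $|\Delta F|\le2^{O(h/T)}$.
\item On every comparable pair at distance $d\ge H^4$, we have $\E|\Delta F|\ge d/(h^{2\epsilon}\sqrt T)$.
\end{enumerate}
\end{theorem}

The proof treats the distance scales from large to small, $T$ of them at a time. Within one such range, a sum $g$ of randomly signed bumps separates pairs with a loss of about $\sqrt T$. Adding these functions over all ranges would be too expensive. Instead we use $g$ to move the cuts that we already have, replacing a cut $A$ by a level set of $u_A\pm g$. (Cuts are also refined scale by scale in the work of Cheeger and Kleiner~\cite{CK} on inverse limits of graphs.)

On a single edge this move is free, because the average of $|a+b|$ and $|a-b|$ is $\max\{|a|,|b|\}$. On a ball it is not free, since $u_A$ and $g$ may vary in independent directions, and this loss would compound from range to range. The following theorem removes it.

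\begin{theorem}\label{thm:clean}
There is $\kappa\in[h^{-\epsilon},1]$, depending only on $h$ and $\epsilon$, with the following property. For all $1$-Lipschitz $u,g:V\to\R$ and all $r\ge1$, there is a finitely supported random pair $(f^+,f^-)$ of $2$-Lipschitz functions such that $|f^\pm-(u\pm\kappa g)|\le Hr$ and
\[
\E\big[\osc(f^+,B(z,s))+\osc(f^-,B(z,s))\big]\le4s(1+h^{-2})\qquad(z\in V,\ 0\le s\le r).
\]
\end{theorem}

We show that around almost every point, either $u$ can be made flatter or $g$ can be made to depend on $u$ alone. The modifications are discrete versions of the width functions of Alberti, Cs\"ornyei and Preiss~\cite{ACP} and of Bate's perturbations~\cite{Bate}. The obstruction to them is a pair of transversal flows with comparable densities. The heart of the paper, Theorem~\ref{thm:web}, shows that such flows do not survive $h^{1/2+\epsilon}$ scales.

\section{Proofs}

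This section proves Theorems~\ref{thm:upper}--\ref{thm:graph}. Two ingredients are left to the Appendix: Lemma~\ref{lem:bumps} is proved in Appendix~\ref{app:bumps}, and Theorem~\ref{thm:clean} in Appendices~\ref{app:web} and~\ref{app:clean}.

\subsection{From graphs to online embeddings -- Theorem \ref{thm:upper}}

We may assume that $m\le 2^n$. For a sequence $x_1,\dots,x_t$ with $t\le n$ and a unit $a>0$, call the array
\[
\ell(i,j)=\min\{\lfloor d(x_i,x_j)/a\rfloor,\,2^{4n}\}
\]
its {\em rounding}. All the arrays that arise in this way, ordered by extension, form a rooted tree $U$ of depth $n$ with $2^{O(n^3)}$ nodes. Join each node to each of its proper ancestors by an edge, whose length $\ell$ is the corresponding entry of the array.

Along a root path these lengths obey the triangle inequality up to an additive $1$. Consider a simple path between comparable nodes that has an inner node. Some three consecutive nodes of it lie on one root path. Indeed, a triple can fail only if its middle node is above the other two. This cannot happen for two consecutive triples, and it does no harm if the outer nodes are comparable. Skipping the middle node adds at most $1$ to the length. By repeating this we see that comparable nodes $v,w$ are at distance at least $\ell(v,w)-2^n$.

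Contract the edges of length $0$, and subdivide the others into unit edges. The new vertices of an edge can be hung below its lower end as a balanced binary tree. Hence the resulting graph $G$ has an elimination tree of depth at most $h=5n$, in which the ends of each original edge are comparable. Apply Theorem~\ref{thm:graph} with
\[
T=\big\lceil\max\{h^{1/2+\epsilon},\,Cn/\log m\}\big\rceil ,
\]
where the constant $C$ is so large that $|\Delta F|\le m^{1/10}$ on edges. For small $\epsilon$ and large $n$ we have $H^4\le2^n$, and $D:=h^{2\epsilon}\sqrt T\le n$.

Take $m'=\lfloor m/5\rfloor$ independent copies $F_i$, and let $\Phi(v)\in\ell_1^{m'}$ have the coordinates $(F_i(v)-F_i(o))/m'$, where $o$ is the root of $U$. For comparable $v,w\in U$ we want
\begin{equation}\label{eq:Phi}
\|\Delta\Phi\|_1=O(\ell(v,w)),\qquad\text{and}\qquad\|\Delta\Phi\|_1\ge\frac{\ell(v,w)}{4D}\quad\text{if }\ell(v,w)\ge2^{2n}.
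\end{equation}
By Chernoff's bound, a given pair fails with probability $\exp(-\Omega(m^{9/10}/n))=\exp(-\Omega(n^{3.5}))$. There are $2^{O(n^3)}$ pairs, so we can fix a map $\Phi$ that satisfies (\ref{eq:Phi}) for all of them.

\medskip\noindent
{\bf Algorithm}\\
For $j\in\Z$ let $a_j=2^{jn}$, and let $v_j(t)\in U$ be the rounding of $x_1,\dots,x_t$ in the unit $a_j$. The image of $x_t$ consists of five blocks of $m'$ coordinates. Block $i$ is
\[
\sum_{j\equiv i\ (\mathrm{mod}\ 5)}a_j\,\Phi(v_j(t)).
\]

Consider two points at distance $d$. By (\ref{eq:Phi}), the $j$th terms of their images differ by $O(\min\{d,a_{j+4}\})$, and they are equal if $d<a_j$. So the sums converge (take the pair $x_1,x_t$), and the expansion is $O(1)$. Now choose $j$ with $a_{j+2}\le d<a_{j+3}$. The $j$th terms differ by at least $d/(8D)$. In the same block, the terms with larger indices agree, and those with smaller indices contribute $O(a_{j-1})=O(2^{-3n}d)$. Thus the distortion is $O(D)$. As $\epsilon$ is arbitrary, Theorem~\ref{thm:upper} follows. \qed

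\subsection{Moving the cuts -- Theorem \ref{thm:graph}}

A single range of scales is handled by a standard construction.

\begin{lemma}\label{lem:bumps}
For every $a>0$ there is a finitely supported random $1$-Lipschitz function $g$ with $|g|\le aH$, such that $\E|\Delta g|=\Omega\big(d/(\sqrt T\log^{3/2}h)\big)$ on every comparable pair at distance $d\in[a,aH]$.
\end{lemma}

Fix a residue modulo $5$. We run one {\em stage} for each $r=H^j$, where $j$ has this residue and $6\le j\le h/T+2$, in decreasing order of $r$. The stage $r$ is responsible for the distances in $[r/H^2,r/H]$. The diameter is below $2^h$, so the five residues together cover all distances $d\ge H^4$. Note that $H$ exceeds every fixed power of $h$.

We maintain a random measure $\mu$ on cuts, initially zero, and the function $F=\sum_A\mu(A)1_A$. At the start of stage $r$ define
\[
\pi(t)=\frac{e^{-|t|/r}}{2r},\qquad\theta(z)=\sum_A\mu(A)\,\pi(u_A(z)),\qquad\bar\theta=\E\theta .
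\]
Thus $\theta$ measures the density of the cuts near $z$. Let $\chi$ be $2-\bar\theta$, truncated to $[0,1]$. Since $\log\bar\theta$ is $(1/r)$-Lipschitz (unless $\bar\theta\equiv0$), the function $\chi$ is $(4/r)$-Lipschitz.

\medskip\noindent
{\bf The stage}\\
Draw $g$ from Lemma~\ref{lem:bumps} with $a=r/H^2$, and draw a uniform sign $\xi$. Both are independent of the past, and both are shared by all the cuts. The new measure $\mu'$ is the sum of two parts. Trivial sets are discarded.
\begin{enumerate}
\item {\em Old cuts.} For each $A$, apply Theorem~\ref{thm:clean} to $u_A$, $g$ and the radius $r/H^4$. Spread the mass $\mu(A)$ according to the law of the set $\{f_A^\xi>t\}$, where $(f_A^+,f_A^-)$ is the random pair and $t$ has density $\pi$.
\item {\em Fresh cuts.} Add the sets $\{\xi\chi g>t\}$, with Lebesgue measure on $t\in\R$.
\end{enumerate}
Observe that $|f_A^\xi-u_A|\le2r/H$, and that $\chi g$ is $2$-Lipschitz.

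\begin{claim}\label{cl:density}
At every stage $\bar\theta\le8$, and always $\theta\le2^{O(h/T)}$.
\end{claim}
\begin{proof}
Let $r'=r/H^5\ge H$, and let $\theta'$ be the density of $\mu'$ at the scale $r'$. Then
\[
\theta'(z)=\int_0^\infty\mu'\{A:A\text{ splits }B_s\}\,\frac{e^{-s/r'}}{2r'^2}\,ds,\qquad B_s=B(z,s+\tfrac12).
\]
The set $\{f_A^\xi>t\}$ splits $B_s$ with probability at most
\[
\pi(u_A(z))\,e^{2/H+(s+1/2)/r}\,\osc(f_A^\xi,B_s).
\]
The oscillation is always at most $2(2s+1)$. For $s+\frac12\le Hr'$, its mean over $\xi$ and the random pair is at most $(2s+1)(1+h^{-2})$. Also,
\[
\int_0^\infty(2s+1)\,e^{2/H+(s+1/2)/r}\,\frac{e^{-s/r'}}{2r'^2}\,ds=1+O(1/H),
\]
and the range $s+\frac12>Hr'$ contributes $O(1/H)$ to this integral. So the old cuts contribute at most $3\theta(z)$ to $\theta'(z)$, and at most $(1+2h^{-2})\bar\theta(z)$ to its mean.

In the same way, the fresh cuts contribute at most $3$. If $\bar\theta(z)>3$, then $\chi$ vanishes on $B(z,r/3)$, and they contribute at most $h^{-2}$. Hence
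\[
\theta'\le3\theta+3,\qquad\E\theta'\le\max\{7,\,(1+3h^{-2})\bar\theta\}.
\]
There are at most $h/T$ stages, and the claim follows.
\end{proof}

An edge at $v$ is split by $\mu'$-mass at most $3\theta(v)+2$. Applied to the last stage, this gives the first item of the theorem.

For the second item, let $v,w$ be comparable, with $d=d(v,w)\in[r/H^2,r/H]$. Let $\Pi$ be the distribution function of $\pi$. Up to an additive constant, the function after stage $r$ is
\[
F'=\sum_A\mu(A)\,\E_{f}\,\Pi(f_A^\xi)+\xi\chi g ,
\]
where $\E_f$ averages over the random pair only. We have $\Delta f_A^\xi=\Delta u_A+\xi\kappa\Delta g+O(d/H)$. Between $f_A^\xi(v)$ and $f_A^\xi(w)$, the density $\pi$ equals $(1+O(1/H))\pi(u_A(v))$. Also $\Delta(\chi g)=\chi(v)\Delta g+O(d/H)$. Therefore
\[
\Delta F'=\sum_A\mu(A)\pi(u_A(v))\,\Delta u_A+\xi\big(\kappa\theta(v)+\chi(v)\big)\Delta g+O\big((\theta(v)+1)\,d/H\big).
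\]
The first term does not depend on $\xi$, and $\bar\theta+\chi\ge1$. It follows that
\[
\E|\Delta F'|\ge\kappa\,\E|\Delta g|-O(d/H).
\]

It remains to check that the later stages do not destroy this separation. In a stage of scale $r$ we have
\[
|\Pi(f_A^\xi(z))-1_A(z)|\le2e^{-|u_A(z)|/r}=4r\,\pi(u_A(z)),
\]
and $|\chi g|\le r$. So such a stage changes $\Delta F$ by $O(r)$ in the mean. All the stages that follow stage $r$ thus change it by $O(r/H^5)=O(d/H)$, which is negligible.

Finally, add the five functions built for the five residues, with independent random signs. The sum has both required properties. \qed

\subsection{The lower bounds -- Theorem \ref{thm:lower}}

{\bf The bound $\sqrt{n/\log m}$.} Let $m<\infty$ and $p=1+1/\ln m$. The norms of $\ell_1^m$ and $\ell_p^m$ agree up to a factor $e$, so we may work in $\ell_p$. There we have the following inequality~\cite{LN}:
\[
\|x-y\|^2+(p-1)\|u-v\|^2\le\|x-u\|^2+\|u-y\|^2+\|y-v\|^2+\|v-x\|^2 .
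\]
As in~\cite{NR}, the adversary holds an edge $xy$ of a diamond graph. He exposes its two midpoints $u,v$, which satisfy $d(u,v)=d(x,y)$, and he moves to the most stretched of the four new edges. Let $c$ be the smallest ratio at the end of the game. In each step the squared ratio of the current edge grows by at least $(p-1)c^2$. So the distortion is $\Omega(\sqrt{(p-1)n})$.

\medskip\noindent
{\bf The bound $n^{1/4}/\sqrt{\log n}$.} The main step is the following lemma. Its adversary exposes only equally spaced {\em portals} on the sides of dyadic squares, as in Arora's approximation scheme~\cite{Aro}. Its analysis is a coarse differentiation argument, in the spirit of~\cite{LR,LS}.

\begin{lemma}\label{lem:runs}
Let $T$ be a large power of $2$. There is a finite family of sequences (runs), each of $O(T^2\log^2T)$ points and of diameter at most $1$, with the following property. If a deterministic online map into $L_1$ has all its ratios in $[1,L]$ on all the runs, then $L=\Omega(\sqrt T)$.
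\end{lemma}

Given the lemma, suppose that the ratios so far range exactly over $[a,b]$. Choose $T=O((b/a)^2)$ so that the bound of the lemma exceeds $4b/a$, and place the runs at distance $1$ from all the earlier points. Some run produces a ratio outside $[a/2,2b]$. The adversary plays this run, and the distortion doubles. Repeating this reaches distortion $D$ with $O(D^4\log^2D)$ points in total, which is the claimed bound.

\begin{proof}[Proof of Lemma \ref{lem:runs}]
Let $s_k=T^{-2k}$ and $\rho_k=s_k/T$ for $0\le k\le T$. Define $N=O(T\log T)$ by $2^{-N}=\rho_T$, and let $P\in[N,2N)$ be a power of $2$. We work on the torus $(\R/\Z)^2$ with the maximum metric. Let $b_k(z)$ be the distance from $z$ to the lines of the grid of mesh $s_k$. For $\omega\in\{0,1\}^T$, the {\em copy of $z$ in the sheet $\omega$} is the point
\[
(z,\ \omega_1b_1(z),\ \dots,\ \omega_Tb_T(z)),
\]
again with the maximum metric. Each sheet is isometric to the torus. If $\omega^k$ is $\omega$ with its $k$th bit flipped, then the copies of $z$ in $\omega$ and in $\omega^k$ are at distance $b_k(z)$.

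The run $(z,\omega)$ has rounds $j=0,\dots,N$. Let $Q_j$ be the dyadic square of side $2^{-j}$ that contains $z$. Its portals are the points of $(2^{-j}/P)\Z^2$ on its boundary and on its two midlines. Round $j$ exposes, in a fixed order and without repetitions, the copies of these portals in all the sheets that agree with $\omega$ on the bits $k$ with $\rho_k>2^{-j}$. A remaining bit affects the copies only if $2^{-j}/P<s_k\le2^{-j}T$. Since $P\le T^2$, there are at most two such bits. So a run has $O(NP)$ points.

Let $F_\omega(z)$ be the image, in the run $(z,\omega)$, of the copy in $\omega$ of the lower left corner of $Q_N$. Only finitely many vectors are involved, so we may assume that they lie in a finite-dimensional $\ell_1$ space. We need two estimates.

{\em Variation.} The map $F_\omega$ is constant on the squares of side $2^{-N}$. Two adjacent such squares meet on a midline of some $Q_j$ that contains both (or on the boundary of $Q_0$, and then let $j=0$). Their runs agree through round $j$. Comparing both with a nearby portal, we see that $F_\omega$ jumps by $O(L(2^{-j}/P+2^{-N}))$ between them. The sides of this kind have total length $O(2^j)$. Hence the total variation of $F_\omega$ is $O(L(N/P+1))=O(L)$.

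{\em Separation.} Let $2^{-j}=\rho_k$. The runs $(z,\omega)$ and $(z,\omega^k)$ agree through round $j$, and that round exposes both copies of a corner of $Q_j$. Hence
\begin{equation}\label{eq:sheets}
b_k(z)-O(L\rho_k)\le\|F_\omega(z)-F_{\omega^k}(z)\|_1\le Lb_k(z)+O(L\rho_k).
\end{equation}

Let $M_\rho$ denote averaging over the shifts in $[0,\rho]^2$. For a coordinate $f$ of $F_\omega$, put $p_k=M_{\rho_k}M_{\rho_{k+1}}\cdots M_{\rho_T}f$. Write $\langle\cdot\rangle$ for the sum over the coordinates, averaged over a uniform $\omega$. The numbers $\Psi_k=\langle\int|\nabla p_k|\rangle$ increase with $k$ and are $O(L)$. Fix $k\ge1$ with $\Psi_k-\Psi_{k-1}=O(L/T)$. Put $p=p_k$, let $p'$ be the corresponding function for $\omega^k$, and let $e=p-p'$.

In what follows $Q$ ranges over the grid squares of side $s_k$. Since $\rho_{k-1}=Ts_k$, splitting an averaging window into whole and partial squares gives
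\begin{equation}\label{eq:cells}
\int|\nabla p_{k-1}|\le\sum_Q\Big|\int_Q\nabla p\Big|+\frac4T\int|\nabla p| .
\end{equation}
Define
\[
\alpha_Q=\int_Q(|\nabla p|+|\nabla p'|),\qquad\gamma_Q=\Big|\int_Q\nabla(p+p')\Big|,\qquad\beta_Q=\int_{\partial Q}|e| .
\]
By (\ref{eq:sheets}), $\langle\sum\beta_Q\rangle=O(L/T)$. The divergence theorem gives $\gamma_Q\ge2|\int_Q\nabla p|-\beta_Q$. Together with (\ref{eq:cells}), this yields
\[
\Big\langle\sum\alpha_Q\Big\rangle=O(L),\qquad\Big\langle\sum(\alpha_Q-\gamma_Q)\Big\rangle=O(L/T).
\]
Let $\tau$ be a unit vector orthogonal to $\int_Q\nabla(p+p')$. By Minkowski's inequality,
\[
\int_Q|\partial_\tau e|\le\sqrt{\alpha_Q^2-\gamma_Q^2}\le\sqrt{2\alpha_Q(\alpha_Q-\gamma_Q)} .
\]
Integrating along the lines in the direction $\tau$ gives $\int_Q|e|\le2s_k(\beta_Q+\int_Q|\partial_\tau e|)$. By Cauchy--Schwarz, $\langle\int|e|\rangle=O(s_kL/\sqrt T)$.

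On the other hand, $\int b_k=s_k/6$, and the variation bound gives $\langle\int|p-f|\rangle=O(L\rho_k)$. So (\ref{eq:sheets}) implies $\langle\int|e|\rangle\ge s_k/6-O(s_kL/T)$. Comparing the two bounds, we get $L=\Omega(\sqrt T)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFGN} I. Abraham, A. Filtser, A. Gupta and O. Neiman. Metric embedding via shortest path decompositions. STOC 2018. arXiv:1708.04073.
\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss. Structure of null sets in the plane and applications. European Congress of Mathematics, EMS, 2005.
\bibitem{Aro} S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. J. ACM 45, 1998.
\bibitem{Bar} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{Bate} D. Bate. Purely unrectifiable metric spaces and perturbations of Lipschitz functions. Acta Math. 224, 2020.
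\bibitem{BFT} S. Bhore, A. Filtser and C. D. T\'oth. Online duet between metric embeddings and minimum-weight perfect matchings. SODA 2024. arXiv:2310.14078.
\bibitem{Bou} J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. Israel J. Math. 52, 1985.
\bibitem{BC} B. Brinkman and M. Charikar. On the impossibility of dimension reduction in $\ell_1$. J. ACM 52, 2005.
\bibitem{CK} J. Cheeger and B. Kleiner. Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$. Geom. Funct. Anal. 23, 2013.
\bibitem{IMSZ} P. Indyk, A. Magen, A. Sidiropoulos and A. Zouzias. Online embeddings. APPROX 2010.
\bibitem{LN} J. R. Lee and A. Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. Geom. Funct. Anal. 14, 2004.
\bibitem{LR} J. R. Lee and P. Raghavendra. Coarse differentiation and multi-flows in planar graphs. Discrete Comput. Geom. 43, 2010.
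\bibitem{LS} J. R. Lee and A. Sidiropoulos. Near-optimal distortion bounds for embedding doubling spaces into $L_1$. STOC 2011.
\bibitem{LLR} N. Linial, E. London and Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. Combinatorica 15, 1995.
\bibitem{NO} J. Ne\v set\v ril and P. Ossona de Mendez. {\em Sparsity}. Springer, 2012.
\bibitem{NR} I. Newman and Y. Rabinovich. Online embedding of metrics. SWAT 2020. Expanded version: arXiv:2303.15945.
\bibitem{Rao} S. Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. SoCG 1999.
\end{thebibliography}

\appendix
\bigskip\noindent{\bf\LARGE Appendix}

\section{Webs in graphs of small depth}\label{app:web}

Fix an integer $q\ge10$. From here on, $O(\cdot)$ hides constants that depend only on $q$, and $h$ is large in terms of $q$. Put
\[
B=\big\lceil h^{1/(2q^3-5q^2)}\big\rceil,\quad S=B^{q^3},\quad K=B^{q(q+2)},\quad N_0=(q^3+1)B^3S,\quad N=N_0\lceil15\log_2h\rceil .
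\]
Thus $N\le h^{1/2+c/q}$ and $K\le h^{c/q}$ for an absolute constant $c$.

In this appendix each vertex $v$ has a {\em position} $(x(v),y(v))\in\R^2$. All distances are distances between positions in the maximum norm, and we write them as $|v-w|$.

\begin{definition}[Web]
A web consists of finitely many {\em curves} and finitely many {\em marks}.

Each curve is horizontal or vertical, and has a weight $\omega>0$. It is indexed by a real interval, whose length is a power of $B$ common to all the curves. To each $B$-adic subinterval $I$ of length $\ell\ge1$ it assigns a connected vertex set, called an {\em arc} of length $\ell$, weight $\omega$ and {\em volume} $\omega\ell$. An arc of length $\ell>1$ is the union of its $B$ children. A horizontal arc is {\em straight} if $x$ maps it into the $10\ell$-neighborhood of $I$, and $y$ varies on it by at most $10(1+\ell/K)$. For vertical arcs, exchange $x$ and $y$.

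Each mark has a positive mass. It lies on one horizontal and one vertical unit arc, and it has a vertex that belongs to both. It also lies on the arcs above these two. We require that every arc carrying a mark be straight, and that the mass on each unit arc be at most the weight of that arc.

The horizontal (vertical) {\em density} is the total mass divided by the total volume of the horizontal (vertical) curves.
\end{definition}

\begin{theorem}\label{thm:web}
If $G$ has an elimination tree of depth at most $h$, then no web with curves of length $B^N$ has both densities at least $h^{-7}$.
\end{theorem}

Call a vertex a {\em site} if none of its proper ancestors has its position in the same square of the unit grid. Let $\#_v(a,s)$ be the number of sites among the ancestors of $v$ that are within distance $s$ of $a$. The next lemma says that a web with few holes can be cut only by using many sites.

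\begin{lemma}\label{lem:phase}
Consider a web with curves of length $BS$ and total volume $M$. Suppose that each unit arc either carries mass at least $1/64$ of its weight, or carries no marks. Call the latter arcs {\em gaps}, and suppose that their total weight $\Gamma$ is at most $M/(B^2S)$. Then the straight arcs of length $S$ whose top $p$ has $\#_p(p,S^2)\le B^{q^3-5q^2}$ have total volume $O(M/B)$.
\end{lemma}

\begin{proof}
The letters $\ell$ and $r$ denote powers of $B$, so they take $O(1)$ values. Put $\eta=1/q$ and $b=q^2+1$. For $0\le i\le b$, put
\[
\sigma_i=B^{2(i-b-1)},\qquad S_i=SB^{b+2-i}.
\]
A vertex $v$ is {\em $(i,r)$-sparse} if $\#_v(v,s)\le\sigma_is^{1-\eta}$ for all real $s\in[r,S_i]$. No vertex is $(i,1)$-sparse, since $\#_v(v,1)\ge1>\sigma_i$. An arc of length $\ell\le S$ is {\em $i$-sparse} if it is straight and its top is $(i,\max\{1,\ell/K\})$-sparse. Let $F_i\le2M$ be the total weight of the $i$-sparse arcs. We shall prove that for $i<b$,
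\begin{equation}\label{eq:rec}
F_i=O(B^{-q})\,(F_{i+1}+M/S)+O(B\Gamma).
\end{equation}
Since $B^{-qb}=B^{-q}/S$, iterating (\ref{eq:rec}) gives $F_0=O(M/(BS))$. This proves the lemma. Indeed, $S_0\le S^2$ and $\sigma_0(S/K)^{1-\eta}\ge B^{q^3-5q^2}$, so the arcs in the statement are $0$-sparse.

\medskip\noindent
{\bf Centers.} Fix $i<b$. For the top $p$ of an $i$-sparse arc of length $\ell$, let $r(p)$ be the least $r$ for which $p$ is $(i,r)$-sparse. Then $B\le r(p)\le\ell/K$. By minimality, $\#_p(p,r)>\sigma_ir^{1-\eta}/B$ for $r=r(p)$.

Fix $r$, and scan the tops with $r(p)=r$ from the root down. Declare $p$ a {\em center} unless some proper ancestor within distance $2r$ is already a center. The centers on a root path have disjoint $r$-balls. Using the sparseness of the deepest relevant center, we obtain the following for every vertex $z$ and all $s$ with $r\le s=O(BS)$:
\begin{equation}\label{eq:pack}
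\text{$z$ has $O\big(B(s/r)^{1-\eta}\big)$ ancestors that are centers within distance $s$.}
\end{equation}

Put $w_{Kr}=2r$, and $w_\ell=22\ell/B$ for $Kr<\ell\le BS$. Then $1+\ell/K\le w_\ell\le\ell$. For a center $c$, let $W(c,\ell)$ be the total weight of the straight arcs of length $\ell$ that are contained in $G_c$ and have a vertex within distance $w_\ell$ of $c$. Let $W(\ell)=\sum_cW(c,\ell)$.

An $i$-sparse arc whose top $p$ has $r(p)=r$ contains a subarc of length $Kr$ through $p$. If this subarc is straight, it is counted in $W(Kr)$. If it is not, it consists of gaps. So it suffices to bound $W(Kr)$ by the right side of (\ref{eq:rec}).

\medskip\noindent
{\bf One step.} Let $\mathcal K$ be the family of all arcs that have length $S$ or are children of $(i+1)$-sparse arcs. Its total weight is at most $\Lambda:=BF_{i+1}+M/S$. Fix a center $c$ and a length $Kr\le\ell\le S$. Among the arcs of length at most $\ell$ that are contained in $G_c$ and have a vertex within distance $22\ell$ of $c$, let $\Lambda(c,\ell)$ be the weight of the straight members of $\mathcal K$, and let $\Gamma(c,\ell)$ be the weight of the gaps. We claim that
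\begin{equation}\label{eq:step}
\ell\,W(c,\ell)=O(w_\ell)\big(W(c,B\ell)+\Lambda(c,\ell)\big)+O(\Gamma(c,\ell)).
\end{equation}
By symmetry, it is enough to bound the part $W_{\rm hor}$ of $W(c,\ell)$ that comes from horizontal arcs. These arcs lie within distance $22\ell$ of $c$, and inside one horizontal strip of height $O(w_\ell)$.

Call a pair $(p,s)$ {\em crowded} if $p$ is an ancestor of $c$ with $|p-c|\le50B\ell$, if $1\le s\le S_{i+1}$, and if $\#_c(p,s)>\sigma_{i+1}s^{1-\eta}$. Every crowded pair has $s<\ell$. Otherwise the sparseness of $c$ would give
\[
\#_c(p,s)\le\#_c(c,s+50B\ell)\le\sigma_i(51Bs)^{1-\eta}\le\sigma_{i+1}s^{1-\eta}.
\]
Let $X$ be the union of the intervals $[x(p)-20s,\,x(p)+20s]$ over all crowded pairs. By Vitali's lemma there are crowded pairs $(p_j,s_j)$ with disjoint balls, such that $X$ is covered by intervals of lengths $O(s_j)$. Moreover,
\[
\sum s_j\le\ell^\eta\sum s_j^{1-\eta}\le\ell^\eta\,\#_c(c,51B\ell)/\sigma_{i+1}=O(\ell/B).
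\]
So a horizontal arc has at most $O(\ell/B)\le\ell/2$ unit arcs that carry a mark whose vertex has its $x$-coordinate in $X$. Consider the marks that lie on the arcs counted in $W_{\rm hor}$ and whose vertex $z$ has $x(z)\notin X$. Their mass is at least
\begin{equation}\label{eq:marks}
\big(\ell W_{\rm hor}/2-\Gamma(c,\ell)\big)/64 .
\end{equation}

Take such a mark. Its vertex $z$ lies in $G_c$. Suppose that a vertical arc of length $\ell'\le B\ell$ carries the mark and is not contained in $G_c$. The top $p$ of this arc is an ancestor of $z$ outside $G_c$, and hence it is an ancestor of $c$. By straightness, $|p-c|\le50B\ell$ and $|x(p)-x(z)|\le20\max\{1,\ell'/K\}$. Since $x(z)\notin X$, the vertex $p$ must be $(i+1,\max\{1,\ell'/K\})$-sparse. In particular $\ell'>1$.

It follows that there is a longest vertical arc of length at most $B\ell$ that carries the mark and is contained in $G_c$. If its length is $B\ell$, it is counted in $W(c,B\ell)$. Otherwise we apply the previous paragraph to its parent, and find that it is counted in $\Lambda(c,\ell)$. Finally, a straight vertical arc of weight $\omega$ carries mass $O(w_\ell)\,\omega$ inside the strip. Comparing this with (\ref{eq:marks}) proves (\ref{eq:step}).

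\medskip\noindent
{\bf Summation.} Sum (\ref{eq:step}) over the centers, and apply (\ref{eq:pack}) to the top of each arc. This gives
\[
W(\ell)=O\Big(\frac{w_\ell}\ell\Big)W(B\ell)+O\big(B(\ell/r)^{1-\eta}\big)\Big(\frac{w_\ell}\ell\,\Lambda+\frac\Gamma\ell\Big).
\]
Also by (\ref{eq:pack}), $W(BS)=O(B(BS/r)^{1-\eta})\,M/(BS)$. The product of the factors $w_t/t$ over $t=Kr,BKr,\dots,\ell$ is $O(r/\ell)$. Unrolling the recursion, and using $r/\ell\le1/K$, we get
\[
W(Kr)=O(BK^{-\eta})\,(\Lambda+M/S)+O(B\Gamma).
\]
Since $K^\eta=B^{q+2}$, this is the bound (\ref{eq:rec}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:web}]
Suppose that such a web exists.

\medskip\noindent
{\bf Removing dense arcs.} Let $\ell_0$ be the current length of the curves. Call an arc of length at least $\ell_0/B^{N_0}$ {\em dense} if its mass exceeds $8\alpha$ times its volume, where $\alpha$ is the density of its direction. Suppose that the dense arcs of one direction carry at least a quarter of the mass. Then keep only these arcs in that direction, keep only their marks, and cut all the curves into arcs of length $\ell_0/B^{N_0}$. In the new web one density has grown by a factor of at least $8$, and the other has dropped by a factor of at most $4$. So their product has doubled.

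Densities never exceed $1$, so this happens at most $14\log_2h$ times. We therefore stop with $\ell_0\ge B^{N_0}$. Delete the marks on the dense arcs, which removes at most half of the mass. Multiply the weights of each direction by its value of $8\alpha$. Let $M$ be the resulting total volume. Now the total mass is at least $M/32$, and every arc of length at least $\ell_0/B^{N_0}$ carries mass at most its volume.

\medskip\noindent
{\bf Pruning.} Let $P=B^3S$, and $\ell_k=\ell_0/(BS)^k$ for $0\le k\le P$. We define families $\mathcal A_k$ of arcs of length $\ell_k$. Start from all the subarcs of members of $\mathcal A_{k-1}$ (or from all the curves, if $k=0$). As long as one of them carries mass less than $1/64$ of its volume, discard it together with its marks. The discarded arcs have disjoint index intervals, so marks of mass at least $M/64$ survive to the end.

Let $M_k$ be the volume of $\mathcal A_k$. Then $M\ge M_0\ge\dots\ge M_P\ge M/64$. Hence at least $P/2$ indices $k<P$ satisfy $M_k-M_{k+1}\le M_k/(B^2S)$.

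\medskip\noindent
{\bf Counting ancestors.} For such an index $k$, take $\mathcal A_k$ as the set of curves, and take the marks that are present once $\mathcal A_{k+1}$ has been defined. Divide positions, lengths and masses by $\ell_{k+1}$. The result satisfies the hypotheses of Lemma~\ref{lem:phase}. So, apart from marks of total mass $O(M/B)$, the horizontal arc of length $S$ that carries a mark has a top $p$ with $\#_p(p,S^2)>B^{q^3-5q^2}$.

The sites counted here are ancestors of the vertex $z$ of the mark, and they lie in distinct unit squares. In the original units, $z$ thus has at least $B^{q^3-5q^2}-9$ ancestors at distances in $(\ell_{k+1},\,2S^2\ell_{k+1}]$. By averaging, some surviving mark has this property for at least $P/4$ indices $k$. Each ancestor is counted for at most two indices. Therefore
\[
h\ge\frac P8\big(B^{q^3-5q^2}-9\big)>B^{2q^3-5q^2}\ge h,
\]
a contradiction.
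\end{proof}

\section{Proof of Theorem \ref{thm:clean}}\label{app:clean}

We keep the parameters of Appendix~\ref{app:web}, with $q$ large in terms of $\epsilon$. Distances are graph distances again. Put
\[
\delta=h^{-3},\qquad L=\lceil20\log_2h\rceil,\qquad\kappa=\frac1{4K^2},\qquad\rho_j=2rB^{Nj}\ \ (0\le j\le L),\qquad R=\rho_L .
\]
Then $\kappa\ge h^{-\epsilon}$, and $4R/\delta\le Hr$. We regard the edges as unit segments on which functions are linear, so that paths may start and end inside edges. Throughout, $y=g/K$, and $x$ denotes some $1$-Lipschitz function.

\subsection{Thin sets}

For $\rho\ge1$, a {\em horizontal $\rho$-path} is a path along which $x$ changes by $\pm\rho B^N$, and reaches its final value only at the end. Divide the interval between the two extreme values $B$-adically. Cutting the path at the first visits of $x$ to the division points yields nested {\em pieces} of {\em sizes} $\ell=\rho,\rho B,\dots,\rho B^N$.

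A piece of size $\ell$ is {\em tame} if $x$ varies on it by at most $4\ell$, and $y$ by at most $4(\rho+\ell/K)$. A piece of size $\rho$ is {\em good} if it and all the pieces containing it are tame. A vertex set is {\em horizontally $\rho$-thin} if, on every horizontal $\rho$-path, at most $\delta^2B^N$ good pieces come within distance $\rho$ of it. For the vertical notions, exchange $x$ and $y$.

\begin{lemma}\label{lem:thin}
For every $\rho\ge1$ and every probability measure $\nu$ on $V$, some set of measure at least $1/3$ is horizontally or vertically $\rho$-thin.
\end{lemma}

\begin{proof}
A {\em loaded} path is a horizontal $\rho$-path in which more than $\delta^2B^N$ good pieces have each been assigned a vertex within distance $\rho$. Its load on $v$ is the number of pieces assigned to $v$. There are finitely many possible load vectors. Choose a weighted family of loaded paths whose total load is at most $\nu$ at every vertex, and is as large as possible in sum. The unsaturated vertices form a horizontally $\rho$-thin set, since otherwise another path could be added. Do the same with vertical paths.

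If both unsaturated sets have measure below $1/3$, then the vertices saturated by both families have measure above $1/3$. At each such vertex, couple the two loads. This defines marks of total mass above $1/3$.

Turn the paths into curves as follows. The arc of a piece consists of the ends of the edges that the piece meets, together with shortest paths from its good subpieces to their assigned vertices. Use the positions $(x,y)/\rho$. Tame pieces then give straight arcs. In each direction the total volume is at most $\delta^{-2}$. So we have a web with both densities at least $\delta^2/3\ge h^{-7}$, contrary to Theorem~\ref{thm:web}.
\end{proof}

Call a pair $(f^+,f^-)$ {\em admissible} if both functions are $2$-Lipschitz and $|f^\pm-(u\pm\kappa g)|\le Hr$. Call a vertex $z$ {\em clean} for this pair if
\[
\osc(f^+,B(z,s))+\osc(f^-,B(z,s))\le4s(1+3\delta)\qquad\text{for all }s\le r .
\]
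Given a probability measure $\nu$, we shall construct an admissible pair whose clean vertices have measure at least $1-3\delta L$. This suffices. There are finitely many possible sets of clean vertices, so the minimax theorem gives a random admissible pair for which each vertex is clean with probability at least $1-3\delta L$. At the other vertices the sum of the oscillations is at most $8s$, and the theorem follows.

\subsection{Flattening $u$}

For $Z\subseteq V$, give an edge the cost $c_Z=\frac12$ if both its ends lie in a ball $B(z,r)$ with $z\in Z$, and the cost $c_Z=1$ otherwise. We maintain a set $Z$ and a function $x$ with $|\Delta x|\le c_Z$ on all edges. Initially $Z=\emptyset$ and $x=u$.

Suppose that for some $j<L$ there is a horizontally $\rho_j$-thin set $Z'$, disjoint from $Z$, with $\nu(Z')\ge\delta$. We claim that every path has $c_{Z\cup Z'}$-cost at least $(1-\delta^2)\Delta x-R$.

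Indeed, cut the path into horizontal $\rho_j$-paths and a remainder, on which $x$ grows by less than $R$. A piece of size $\ell$ that is not tame has length above $4\ell$, so it costs at least $\ell$. A good piece farther than $\rho_j$ from $Z'$ has the same cost under $c_Z$ and under $c_{Z\cup Z'}$, so it costs at least its size. The other good pieces account for at most a $\delta^2$ fraction of the total size. This proves the claim.

Now replace $Z$ by $Z\cup Z'$, and replace $x$ by
\[
v\mapsto\min_{a\in V}\big[(1-\delta^2)x(a)+\operatorname{dist}_{c_{Z\cup Z'}}(a,v)\big].
\]
The invariant is preserved. By the claim, the new function is within $R$ of $(1-\delta^2)x$.

This step can be made at most $1/\delta$ times. When it is no longer possible, we have $|x-\lambda u|\le R/\delta$ for some $\lambda\in[1-\delta,1]$. From now on $x$ and $Z$ are fixed.

For each $j<L$, apply Lemma~\ref{lem:thin} repeatedly, with $\rho=\rho_j$, to the part of $\nu$ that is outside $Z$ and not yet covered. As long as this part has mass at least $3\delta$, the lemma gives a thin subset of it with mass at least $\delta$. This subset must be vertically thin, since the flattening has stopped. After $O(\log h)$ rounds the uncovered mass is below $3\delta$. Let $Y_j$ be the union of the sets found, and let $Y=\bigcap_{j<L}Y_j$. Then $\nu(Z\cup Y)\ge1-3\delta L$. Moreover, for every $j<L$,
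\begin{equation}\label{eq:quarter}
\text{on a vertical $\rho_j$-path, at most $B^N/4$ good pieces come within $\rho_j$ of $Y$.}
\end{equation}

\subsection{Aligning $g$}

A {\em chain} is a sequence of moves of two kinds. A move along an edge costs $2K^2$. A {\em jump} between two vertices $a,a'$ of a ball $B(z,r)$ with $z\in Y$ costs $2K^2|x(a)-x(a')|+\delta\,d(a,a')$.

\begin{claim}\label{cl:chain}
Every chain has cost at least $\Delta g-KR$.
\end{claim}

\begin{proof}
Suppose that a chain has $\Delta g\ge KR$ and cost $C<\Delta g$. Replace each jump by a shortest path. Such a path has length at most $2r$, and it stays within $2r$ of $Y$. We obtain a path of length at most $C/\delta$. Let $y_0$ be the initial value of $y$, and stop the path when $y$ first reaches $y_0+J$, where $J=R\lfloor\Delta y/R\rfloor\ge\Delta y/2$.

Cut this path into {\em $j$-steps}: a $j$-step ends when $y$ visits a point of $y_0+\rho_j\Z$ different from the last one visited. Let $V_j$ be $\rho_j$ times the number of $j$-steps. Since $y$ is $(1/K)$-Lipschitz,
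\[
J\le V_L\le\dots\le V_0\le C/(\delta K)\le2J/\delta .
\]
Hence $V_j\le\frac54V_{j+1}$ for some $j<L$. Put $\rho=\rho_j$ and $V^*=V_{j+1}$. The $(j+1)$-steps are vertical $\rho$-paths of total size $V^*$, and their pieces are unions of $j$-steps. They are covered by pieces of the following four kinds.
\begin{enumerate}
\item Maximal pieces on which $y$ varies by more than $4\ell$, where $\ell$ is the size. Such a piece consists of more than $2\ell/\rho$ steps, while every piece consists of at least $\ell/\rho$ steps. So their total size is at most $V_j-V^*\le V^*/4$.
\item Maximal pieces on which $x$ varies by more than $4(\rho+\ell/K)$. Each move has length at most $\rho$, so such a piece contains whole moves with $\sum|\Delta x|\ge4\ell/K$. These cost at least $8K\ell$. So the total size is at most $C/(8K)$.
\item Pieces of size $\rho$ that are farther than $\rho$ from $Y$. Such a piece meets no jump and has length at least $K\rho$. So the total size is at most $C/(2K^3)$.
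\item Good pieces within $\rho$ of $Y$. By (\ref{eq:quarter}), their total size is at most $V^*/4$.
\end{enumerate}
Thus $V^*/2\le C/(4K)$. But $V^*\ge J\ge\Delta g/(2K)$, so $C\ge\Delta g$, a contradiction.
\end{proof}

Let $g'(v)$ be the minimum of $g(a)$ plus the cost of a chain from $a$ to $v$, over all $a$ and all chains. By Claim~\ref{cl:chain}, $g-KR\le g'\le g$. The function $\kappa g'$ is $\frac12$-Lipschitz. Define
\[
f^\pm=x/\lambda\pm\kappa g' .
\]
This pair is admissible. We check that every $z\in Z\cup Y$ is clean. Let $s\le r$.

If $z\in Z$, then on $B(z,s)$ we have $|x-x(z)|\le s/2$. Hence $|f^\pm-f^\pm(z)|\le s/\lambda$ there, and the two oscillations add up to at most $4s/\lambda$.

If $z\in Y$, then the jump costs show that $\kappa|\Delta g'|\le|\Delta x|/\lambda+\delta s$ for all pairs in $B(z,s)$. Let $x$ attain its maximum on this ball at $a$, and its minimum at $a'$. Then, for both signs,
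\[
f^\pm(a')-\delta s\le f^\pm\le f^\pm(a)+\delta s\qquad\text{on }B(z,s).
\]
When we add the two oscillations, the terms with $g'$ cancel. The sum is at most
\[
2\big(x(a)-x(a')\big)/\lambda+4\delta s\le4s(1+3\delta).
\]
This completes the proof of Theorem~\ref{thm:clean}. \qed

\section{Proof of Lemma \ref{lem:bumps}}\label{app:bumps}

We use the ball carving of Bartal~\cite{Bar} and the signed distance functions of Rao~\cite{Rao}, along the lines of~\cite{IMSZ,BFT}.

Let $\beta$ range over the values $2^ja/(10\ln h)$ with $0\le j\le T$. For each $\beta$, give every vertex $c$ a uniform sign $\xi_c$ and an exponential radius $R_c$ with mean $\beta$, all independent. Let $c(v)$ be the highest ancestor $c$ of $v$ with $d(v,c)\le R_c$. Define
\[
g_\beta(v)=\xi_{c(v)}\min\Big\{\beta,\ \min_{c\text{ an ancestor of }c(v)}|d(v,c)-R_c|\Big\}.
\]
This function is $1$-Lipschitz on every comparable pair $v,w$. That is clear if $c(v)=c(w)$. Otherwise, the higher of these two vertices, call it $c$, is an ancestor of both $v$ and $w$. Exactly one of $v,w$ is within $R_c$ of $c$, and hence $|g_\beta(v)|+|g_\beta(w)|\le d(v,w)$.

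Let $g_0=\sum_\beta g_\beta/Q$, where $Q=4\sqrt{(T+1)\ln h}$. Then $|g_0|\le aH$. By Hoeffding's inequality, a comparable pair has $|\Delta g_0|>d$ with probability at most $2h^{-8}$.

Define $g$ from the root down. Let $g(v)$ be the value closest to $g_0(v)$ that lies in $[-aH,aH]$ and satisfies $|g(v)-g(c)|\le d(v,c)$ for all proper ancestors $c$ of $v$. Such a value exists, because the intervals involved meet pairwise. The function $g$ is $1$-Lipschitz on the edges, and hence everywhere. For each $w$, with probability at least $1-2h^{-6}$, it agrees with $g_0$ on all the ancestors of $w$.

Now let $v$ be an ancestor of $w$ at distance $d\in[a,aH]$. Choose $\beta$ with $10\beta\ln h\le d<20\beta\ln h$. Consider the highest ancestor $c$ of $w$ with $R_c>d(w,c)-\beta$. Since the exponential law is memoryless, $R_c\ge d(w,c)+\beta$ with probability at least $e^{-2}$, and in that case $|g_\beta(w)|=\beta$. The event $c(v)=c(w)$ requires a radius of at least $5\beta\ln h$, so it has probability at most $h^{-4}$. If $|g_\beta(w)|=\beta$ and $c(v)\ne c(w)$, then one of the two values of $\xi_{c(w)}$ gives $|\Delta g_0|\ge\beta/Q$.

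Altogether, $|\Delta g|\ge\beta/Q$ with probability at least $1/20$, which is the required bound. Only finitely many expectations matter, so by Carath\'eodory's theorem we may take $g$ to be finitely supported. \qed

\end{document}
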